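\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\rh}{\rightharpoonup}
\newcommand{\io}{\int_\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{On steady flows of power-law fluids below the exponent $6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the system $\alpha u+\dv(u\otimes u)-\dv S(x,Du)+\nabla\pi=f$, $\dv u=0$ in a bounded open subset of $\R^n$, where $\alpha\ge0$ and the stress $S$ grows like $|Du|^{p-1}$. The known existence theory for large data requires $p>2n/(n+2)$. We prove existence for $p>2(n-1)/(n+1)$, hence for every $p>1$ in dimension three. If $\alpha>0$ or $p\ge 2n/(n+2)$, the solution is a weak solution in the usual sense. Otherwise the kinetic energy can be infinite, and the solution satisfies the balance of momentum in integral form, with no defect measure. The proof shows that almost every hypersurface is free of concentration, and deduces a.e.\ convergence of $Du_k$ from the balance of angular momentum on small balls. An appendix treats fluids with a yield stress.
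\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fluids whose viscosity decreases with the shear rate are commonly described by a power law. Their steady flows in a bounded open set $\Omega\subset\R^n$ are governed by
\begin{equation}\label{system}
\begin{cases}
\alpha u+\dv(u\otimes u)-\dv S(x,Du)+\nabla\pi=f&\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $Du=\frac12(\nabla u+\nabla u^T)$. The model stress is $S=(\mu+|Du|^2)^{(p-2)/2}Du$ with $\mu\ge0$ and $p>1$. The classical problem has $\alpha=0$. A term with $\alpha>0$ represents linear friction, and it also arises from one implicit time step of the evolution problem.

Existence for large data has been extended to smaller and smaller $p$. Ladyzhenskaya \cite{Lad} and J.-L. Lions \cite{Lions} used monotone operators for $p\ge3n/(n+2)$. Frehse, M\'alek, Steinhauer \cite{FMS1} and R\r{u}\v{z}i\v{c}ka \cite{Ruz} reached $p>2n/(n+1)$. By means of the Lipschitz truncation of Acerbi and Fusco \cite{AcF}, Frehse, M\'alek and Steinhauer \cite{FMS2} then obtained
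\begin{equation}\label{known}
p>\frac{2n}{n+2},
\end{equation}
that is, $p>6/5$ in $\R^3$. See \cite{DMS,BDF} for refinements, \cite{BGMS} for implicit constitutive laws and \cite{DRW} for the evolution problem.

Condition \eqref{known} says that $W_0^{1,p}$ embeds compactly in $L^2$, and all these proofs rely on it. Without it, $u_k\otimes u_k$ may concentrate along a sequence of approximate solutions. This obstructs the passage to the limit in the convective term, and also in $S(x,Du_k)$. For the evolution problem with $p<2n/(n+2)$ there are generalized solutions containing a defect measure \cite{AF}, and nonunique solutions produced by convex integration \cite{BMS}. We know of no large-data existence theorem for the steady problem in this range.

Here we consider \eqref{system} for $n\ge3$ and
\begin{equation}\label{range}
\frac{2(n-1)}{n+1}<p<2.
\end{equation}
For $n=3$ the lower bound is $1$. The upper bound is harmless in view of \eqref{known}. Let $\Sym$ be the space of symmetric $n\times n$ matrices. We assume that $S:\Omega\times\Sym\to\Sym$ is a Carath\'eodory function and that, for some $c_0,c_1>0$, a.e.\ $x$ and all $A\ne A'$,
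\begin{gather}
|S(x,A)|\le c_1(1+|A|)^{p-1},\qquad S(x,A):A\ge c_0|A|^p-c_1,\label{growth}\\
(S(x,A)-S(x,A')):(A-A')>0.\label{monotone}
\end{gather}
We write $S(Du)$ for $S(\cdot,Du)$ and $|\cdot|_r$ for the $L^r$-norm. Put
\[
\cV:=\{\vp\in C_0^\infty(\Omega,\R^n):\dv\vp=0\}
\]
and let $V_r$ be the closure of $\cV$ in $W_0^{1,r}(\Omega,\R^n)$. The energy space is $X:=W_0^{1,p}(\Omega,\R^n)$ if $\alpha=0$, and $X:=W_0^{1,p}\cap L^2(\Omega,\R^n)$ if $\alpha>0$. Forces are written as $f=-\dv F$ with $F\in L^m(\Omega,\Sym)$, $1<m\le2$. Since $H_0^1\subset X$, Korn's inequality and the Riesz theorem give such a representation, with $m=2$, for every $f\in X^*$.

As usual, $u\in V_p\cap L^2_{loc}$ is a \emph{weak solution} if
\begin{equation}\label{weak}
\io\big(S(Du)-F-u\otimes u\big):D\vp\,dx+\alpha\io u\cdot\vp\,dx=0\qquad\text{for all }\vp\in\cV.
\end{equation}
For $p<2n/(n+2)$ a field $u\in V_p$ need not belong to $L^2_{loc}$. By \eqref{range}, however, it is square integrable on almost every translate of a hypersurface (Lemma \ref{lem:slice}). So fluxes of momentum are still defined, and we can state the balance law in integral form.

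Call $\Phi$ a \emph{block field} if
\[
\Phi=\sum_{j=1}^J\mathbf 1_{U_j}R_j\qquad\text{and}\qquad\dv\Phi=0\ \text{ in the sense of distributions},
\]
where the $U_j$ are bounded Lipschitz domains and the $R_j(y)=A_jy+b_j$, $A_j^T=-A_j$, are rigid velocity fields. Then $D\Phi$ is a measure carried by $\bigcup_j\partial U_j$. For an $\Sym$-valued function $T$ and $x\in\Omega_\Phi:=\{x:x+\bigcup_j\overline{U_j}\subset\Omega\}$, set
\[
P_\Phi[T](x):=\int T(x+y):dD\Phi(y)=-\sum_{j=1}^J\int_{\partial U_j}T(x+y)\nu_j(y)\cdot R_j(y)\,d\cH^{n-1}(y),
\]
where $\nu_j$ is the outer normal. A pressure $T=\pi I$ contributes nothing, because $\dv\Phi=0$. We call $u\in V_p$ a \emph{flux solution} if, for every block field $\Phi$,
\begin{equation}\label{flux}
P_\Phi\big[S(Du)-F-u\otimes u\big](x)+\alpha\int u(x+y)\cdot\Phi(y)\,dy=0\qquad\text{for a.e. }x\in\Omega_\Phi.
\end{equation}
This is the principle of virtual power for piecewise rigid incompressible motions. When $\Phi$ is the rotation of a ball about its centre, it is the balance of angular momentum for that ball. The two notions of solution agree whenever both make sense.

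\begin{Prop}\label{prop:equiv}
A field $u\in V_p\cap L^2_{loc}$ is a weak solution if and only if it is a flux solution. Moreover, any flux solution satisfies the identity in \eqref{weak} for all $\vp\in\cV$ supported in an open set on which $u$ is square integrable.
\end{Prop}

We can now state the existence theorem. No smallness of $f$ and no regularity of $\partial\Omega$ are required.

\begin{Th}\label{thm:main}
Assume \eqref{range}--\eqref{monotone}, and let $\alpha\ge0$, $f\in X^*$. Then \eqref{system} has a flux solution $u\in V_p\cap X$ such that
\begin{equation}\label{energy}
\io S(Du):Du\,dx+\alpha\io|u|^2\,dx\le\langle f,u\rangle.
\end{equation}
If $\alpha>0$ or $p\ge2n/(n+2)$, then $u$ is a weak solution.
\end{Th}

The endpoint $p=2n/(n+2)$, where concentration occurs only at countably many points, is the easiest case beyond \eqref{known} and may be accessible by other means. The point of the theorem is the interval below it. The proof rests on a compactness property which needs no bound on the kinetic energy.

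\begin{Th}\label{thm:compact}
Assume \eqref{range}--\eqref{monotone}. Let $u_k$ be flux solutions with forces $-\dv F_k$. Suppose that $F_k\to F$ in $L^m(\Omega,\Sym)$ for some $m>1$, and that $u_k\rh u$ in $V_p$. Then $Du_k\to Du$ a.e.\ along a subsequence, and $u$ is a flux solution with force $-\dv F$.
\end{Th}

In the case not covered by the last sentence of Theorem \ref{thm:main}, the class of weak solutions is not closed even under strong convergence.

\begin{Th}\label{thm:example}
Let $n=3$, $\alpha=0$ and $1<p<6/5$. There are weak solutions $u_k\in\cV$ with forces $-\dv F_k$ such that $F_k\to F$ in $L^{p'}$, $u_k\to u$ in $V_p$ and $u\notin L^2_{loc}$. The limit $u$ is a flux solution with equality in \eqref{energy}.
\end{Th}

Thus, for $\alpha=0$ and $p<2n/(n+2)$, we do not claim that the solution in Theorem \ref{thm:main} is square integrable. We do not know whether it can be chosen so when $f$ is smooth. For $n\ge4$ we also leave open the range $p\le2(n-1)/(n+1)$.

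Our starting point is the argument of Arkoudis, Mederski and Szulkin \cite[Sections 3, 4 and Appendix A]{AMS} for critical equations of curl-curl and Lane--Emden type. They show that concentration is confined to a finite set, and they test the equation away from that set. Strict monotonicity then gives a.e.\ convergence of the highest derivative, which suffices for passing to the limit. We follow this scheme. For $p<2n/(n+2)$ the concentration points may be dense, so we work on almost every hypersurface rather than on an open set. The new ingredient is Lemma \ref{lem:torque}: the viscous and convective torques on a sphere balance each other, and interpolating between their very different bounds shows that both are small on small spheres.

Several other ideas come from earlier work. Concentrations which do not affect the limit equation were discovered by DiPerna and Majda \cite{DM} for planar steady Euler flows. The relation between virtual work and balance laws on almost all subbodies goes back to Antman and Osborn \cite{AO}. The truncation step in Proposition \ref{prop:key} is that of \cite{FMS2,DMS}; see also \cite{BM}.

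Section \ref{sec:setting} collects the tools and proves Proposition \ref{prop:equiv}. Section \ref{sec:cca} contains the concentration analysis, which leads to Proposition \ref{prop:key}. The three theorems are proved in Section \ref{sec:proofs}, and Appendix \ref{app} extends Theorem \ref{thm:main} to fluids with a yield stress.

\section{Functional setting and preliminaries}\label{sec:setting}

Functions on $\Omega$ are extended by zero, $B_s$ is the ball of radius $s$ centred at $0$, and $\|\cdot\|_{1,p}$ is the norm of $W^{1,p}$. We fix a radial $\eta\in C_0^\infty(B_1)$ with $\int\eta=1$ and put $\eta_\rho(z):=\rho^{-n}\eta(z/\rho)$.

Let $\Gamma$ be a compact Lipschitz hypersurface. By Fubini's theorem, changing $v$ on a null set does not change $v(x+\cdot)|_\Gamma$, up to an $\cH^{n-1}$-null set, for a.e.\ $x$. So the expressions below do not depend on the choice of representatives.

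\begin{Lem}\label{lem:slice}
There is $\kappa\in(0,1)$ such that the following holds for all $v\in W^{1,p}(\R^n,\R^n)$.

{\rm(i)} If $\Gamma$ is the boundary of a bounded Lipschitz domain, then
\[
\int_{\R^n}\|v(x+\cdot)\|_{L^2(\Gamma)}^p\,dx\le C_\Gamma\,|v|_p^{\kappa p}\,\|v\|_{1,p}^{(1-\kappa)p}.
\]

{\rm(ii)} For $s>0$ let
\[
\bar v_s(x):=\fint_{\partial B_s}v(x+y)\,d\cH^{n-1}(y),\qquad
o_s(x):=\Big(\fint_{\partial B_s}|v(x+y)-\bar v_s(x)|^2\,d\cH^{n-1}(y)\Big)^{1/2}.
\]
Then $|\bar v_s|_p\le|v|_p$ and $|o_s|_p\le Cs|\nabla v|_p$, with $C$ independent of $s$.
\end{Lem}

\begin{proof}
By density and Fatou's lemma we may assume $v\in C_0^\infty$. We have $p<2\le n-1$, and the lower bound in \eqref{range} is equivalent to
\[
q:=\frac{(n-1)p}{n-1-p}>2.
\]
The Sobolev inequality on the $(n-1)$-dimensional manifold $\Gamma$ gives, for every $x$,
\[
\|v(x+\cdot)\|_{L^q(\Gamma)}^p\le C\int_\Gamma\big(|v|^p+|\nabla v|^p\big)(x+y)\,d\cH^{n-1}(y).
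\]
The integral of the right-hand side over $x$ is at most $C\|v\|_{1,p}^p$. Similarly,
\[
\int_{\R^n}\|v(x+\cdot)\|_{L^p(\Gamma)}^p\,dx=\cH^{n-1}(\Gamma)\,|v|_p^p.
\]
Define $\kappa$ by $\frac12=\frac\kappa p+\frac{1-\kappa}q$. H\"older's inequality, first on $\Gamma$ and then in $x$, yields (i).

The first estimate in (ii) is Minkowski's inequality. The Sobolev--Poincar\'e inequality on the unit sphere gives, after scaling,
\[
o_s(x)^p\le Cs^p\fint_{\partial B_s}|\nabla v(x+y)|^p\,d\cH^{n-1}(y).
\]
Integration over $x$ gives the second estimate.
\end{proof}

In particular, all terms of \eqref{flux} are defined for a.e.\ $x$ whenever $u\in V_p$.

\begin{Lem}\label{lem:equiv}
Let $\Omega'\subset\R^n$ be open, $T\in L^1_{loc}(\Omega',\Sym)$ and $b\in L^1_{loc}(\Omega',\R^n)$. The following are equivalent.

{\rm(a)} $\int(T:D\vp+b\cdot\vp)\,dx=0$ for all solenoidal $\vp\in C_0^\infty(\Omega',\R^n)$.

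{\rm(b)} $P_\Phi[T](x)+\int b(x+y)\cdot\Phi(y)\,dy=0$ for every block field $\Phi$ and a.e.\ $x\in\Omega'_\Phi$.
\end{Lem}

\begin{proof}
Let $\Phi$ be a block field and $\zeta\in C_0^\infty(\Omega'_\Phi)$. Then $\zeta*\Phi$ is smooth, solenoidal and compactly supported in $\Omega'$. Fubini's theorem gives
\begin{equation}\label{fubini}
\int\big(T:D(\zeta*\Phi)+b\cdot(\zeta*\Phi)\big)dx=\int\zeta(x)\Big(P_\Phi[T](x)+\int b(x+y)\cdot\Phi(y)\,dy\Big)dx.
\end{equation}
Hence (a) implies (b).

For the converse, let $\vp$ be as in (a). We approximate it by its lowest order Raviart--Thomas interpolant \cite{RT}. Take a periodic triangulation of $\R^n$ and scale it by $h>0$. For a simplex $K$ with facets $E_0,\dots,E_n$, the map
\[
\R^n\ni c\mapsto\Big(\int_{E_i}c\cdot\nu\,d\cH^{n-1}\Big)_{i=0}^n
\]
is injective. It is therefore an isomorphism onto the hyperplane of vectors whose coordinates sum to zero. Since $\dv\vp=0$, there is a unique $c_K\in\R^n$ with the same flux as $\vp$ through each facet of $K$.

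Set $\Phi_h:=\sum_K\mathbf 1_Kc_K$, omitting the simplices which do not meet $\supp\vp$; for these $c_K=0$. The normal components of $\Phi_h$ agree across facets, so $\Phi_h$ is a block field. Only finitely many shapes of simplices occur. Hence, applying the inverse of the above map to the fluxes of $\vp-\vp(x_K)$ with $x_K\in K$, we get $|\Phi_h-\vp|_\infty\le Ch|\nabla\vp|_\infty$.

For small $\delta$ and $h$ we may take $\zeta=\eta_\delta$ and $\Phi=\Phi_h$ in \eqref{fubini}. By (b), the identity in (a) holds for $\eta_\delta*\Phi_h$. As $h\to0$ these fields converge in $C^1$ to $\eta_\delta*\vp$, with supports in a fixed compact subset of $\Omega'$. Letting $h\to0$ and then $\delta\to0$, we obtain (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equiv}]
Apply Lemma \ref{lem:equiv} with $T=S(Du)-F-u\otimes u$ and $b=\alpha u$, either on $\Omega$ or on the open subset in question.
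\end{proof}

\begin{Rem}
By Lemma \ref{lem:equiv}, condition \eqref{flux} does not depend on the choice of $F$ representing $f$. If $u$ is a flux solution, then \eqref{flux} shows that $P_\Phi[u\otimes u]$ is locally integrable. The proof above then shows that \eqref{weak} holds for every $\vp\in\cV$, provided $\int u\otimes u:D\vp$ is read as
\[
\lim_{\delta\to0}\lim_{h\to0}\int\eta_\delta(x)\,P_{\Phi_h}[u\otimes u](x)\,dx.
\]
This expression involves only $u$ and $\vp$. So a flux solution determines its force up to a gradient, just as a weak solution does.
\end{Rem}

We shall use two known results. The first is contained in \cite[Theorem 2.5]{DMS}.

\begin{Lem}\label{lem:trunc}
Let $B$ be a ball, let $y_k\rh0$ in $W_0^{1,p}(B,\R^n)$ and let $\eps>0$. There is a bounded sequence $(z_k)\subset W_0^{1,\infty}(B,\R^n)$ such that $z_k\to0$ uniformly and, with $E_k:=\{z_k\ne y_k\}$,
\[
\limsup_{k\to\infty}\int_{E_k}(1+|\nabla z_k|^p)\,dx\le\eps^p.
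\]
\end{Lem}

The second is Bogovski\u{\i}'s theorem \cite[Section III.3]{Galdi}. On a ball $B$ there is a linear operator $\mathcal B$ which, for every $1<r<\infty$, maps the functions in $L^r(B)$ of mean zero boundedly into $W_0^{1,r}(B,\R^n)$ and satisfies $\dv\mathcal Bg=g$.

\section{Concentration analysis on hypersurfaces}\label{sec:cca}

This section does not use the constitutive law. Fix $1<a<m\le2$, and let $a'$ be the conjugate exponent of $a$. A pair $(v,\sigma)\in V_p\times L^m(\Omega,\Sym)$ is called \emph{balanced} if, for every block field $\Phi$,
\begin{equation}\label{balanced}
P_\Phi[\sigma](x)+\alpha\int v(x+y)\cdot\Phi(y)\,dy=P_\Phi[v\otimes v](x)\qquad\text{for a.e. }x\in\Omega_\Phi.
\end{equation}
So $u$ is a flux solution exactly when $(u,S(Du)-F)$ is balanced.

\begin{Lem}\label{lem:closed}
If the pairs $(v_k,\sigma_k)$ are balanced, $v_k\rh v$ in $V_p$ and $\sigma_k\rh\sigma$ in $L^m$, then $(v,\sigma)$ is balanced.
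\end{Lem}

\begin{proof}
Fix $\Phi$. By the Rellich theorem, $v_k\to v$ in $L^p$. Lemma \ref{lem:slice}(i) then gives, along a subsequence,
\[
v_k(x+\cdot)\to v(x+\cdot)\quad\text{in }L^2(\partial U_j)\qquad\text{for all }j\text{ and a.e. }x.
\]
Hence $P_\Phi[v_k\otimes v_k]\to P_\Phi[v\otimes v]$ a.e.\ in $\Omega_\Phi$. The left-hand side of \eqref{balanced} is a bounded linear map from $L^p\times L^m$ to $L^{\min\{p,m\}}(\Omega_\Phi)$, so it converges weakly. A weak limit and an a.e.\ limit of the same sequence coincide.
\end{proof}

For $\xi,\nu\in\R^n$ put $\xi\wedge\nu:=\frac12(\xi\otimes\nu-\nu\otimes\xi)$. Then $A:(\xi\wedge\nu)=\xi\cdot A\nu$ for skew-symmetric $A$. The normalized torque of a stress $T$ on the sphere of centre $x$ and radius $s$ is
\[
\tau_s[T](x):=\fint_{\partial B_s}\big(T(x+y)\nu\big)\wedge\nu\,d\cH^{n-1}(y),\qquad\nu=\frac y{|y|}.
\]
Let $\Omega_s:=\{x\in\Omega:\dist(x,\partial\Omega)>s\}$. Since $p/2<1<a<m$, we can define $\gamma\in(0,1)$ by
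\[
\frac1a=\frac{2\gamma}p+\frac{1-\gamma}m.
\]

\begin{Lem}\label{lem:torque}
Let $(v,\sigma)$ be balanced and $\|v\|_{1,p}+|\sigma|_m\le M$. Then
\[
\|\tau_s[\sigma]\|_{L^a(\Omega_s)}\le Cs^\gamma\qquad\text{for }0<s\le1,
\]
where $C$ depends only on $M,n,p,m,a,\alpha$ and $|\Omega|$.
\end{Lem}

\begin{proof}
Minkowski's inequality gives
\begin{equation}\label{high}
\|\tau_s[\sigma]\|_{L^m(\Omega_s)}\le|\sigma|_m\le M.
\end{equation}
We obtain a second bound from the equation. For skew-symmetric $A$, the field $\Phi(y)=\mathbf 1_{B_s}(y)Ay$ is a block field, because $\operatorname{tr}A=0$ and $Ay\cdot\nu=0$. Moreover,
\[
P_\Phi[T]=-s\,\cH^{n-1}(\partial B_s)\,A:\tau_s[T].
\]
Using \eqref{balanced} with $A$ running through a basis, we find
\begin{equation}\label{torquebalance}
|\tau_s[\sigma](x)|\le|\tau_s[v\otimes v](x)|+\alpha s\fint_{B_s}|v(x+y)|\,dy\qquad\text{for a.e. }x\in\Omega_s.
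\end{equation}
A constant vector $c$ produces no torque, since
\[
\fint_{\partial B_s}(c\cdot\nu)\,c\wedge\nu\,d\cH^{n-1}=\frac1n\,c\wedge c=0.
\]
Take $c=\bar v_s(x)$ and use $|v\otimes v-c\otimes c|\le|v-c|^2+2|c|\,|v-c|$. In the notation of Lemma \ref{lem:slice}(ii), this gives
\[
|\tau_s[v\otimes v]|\le o_s^2+2|\bar v_s|\,o_s.
\]
Insert this in \eqref{torquebalance}, raise to the power $p/2<1$ and integrate. By the Cauchy--Schwarz inequality and Lemma \ref{lem:slice}(ii),
\begin{equation}\label{low}
\int_{\Omega_s}|\tau_s[\sigma]|^{p/2}\,dx\le|o_s|_p^p+2|\bar v_s|_p^{p/2}|o_s|_p^{p/2}+(\alpha s)^{p/2}|\Omega|^{1/2}|v|_p^{p/2}\le Cs^{p/2}.
\end{equation}
H\"older's inequality in the form $|g|_a\le|g|_{p/2}^\gamma|g|_m^{1-\gamma}$ is valid also for $p/2<1$. Together with \eqref{high} and \eqref{low} it gives the assertion.
\end{proof}

Next we write the small scales of a solenoidal field as a superposition of rotations.

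\begin{Lem}\label{lem:mollify}
Let $(v,\sigma)$ and $M$ be as in Lemma \ref{lem:torque}. If $\vp\in W^{1,a'}(\R^n,\R^n)$ is solenoidal, $\supp\vp\subset\Omega$ and $0<\delta<\min\{1,\dist(\supp\vp,\partial\Omega)\}$, then
\[
\Big|\io\sigma:D(\vp-\eta_\delta*\vp)\,dx\Big|\le C\delta^\gamma|\nabla\vp|_{a'},
\]
where $C$ depends only on $\eta$ and on the quantities listed in Lemma \ref{lem:torque}.
\end{Lem}

\begin{proof}
Since $\sigma\in L^a$, by mollification we may assume $\vp\in\cV$. Let $\omega_{ij}:=\partial_j\vp_i-\partial_i\vp_j$, and sum over repeated indices. Direct differentiation gives $\partial_\rho\eta_\rho=-\rho^{-1}\dv(z\eta_\rho)$. Hence
\[
\partial_\rho(\eta_\rho*\vp_i)=-\rho^{-1}(z_j\eta_\rho)*\partial_j\vp_i.
\]
As $\eta$ is radial, $z\eta_\rho=\nabla g_\rho$ for a radial $g_\rho\in C_0^\infty(\R^n)$. So $(z_j\eta_\rho)*\partial_i\vp_j=g_\rho*\partial_i\dv\vp=0$, and therefore
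\begin{equation}\label{reproducing}
\partial_\rho(\eta_\rho*\vp)(y)=-\frac1\rho\int\eta_\rho(y-x)\,\omega(x)(y-x)\,dx.
\end{equation}

Denote by $\eta_\rho'$ the radial derivative of $\eta_\rho$. If $A$ is skew-symmetric and $T\in\Sym$, then
\[
T:\nabla\big(\eta_\rho(z)Az\big)=\eta_\rho'(|z|)\,|z|\,T\nu\cdot A\nu,\qquad\nu=\frac z{|z|}.
\]
We use this with $A=\omega(x)$ and $T=\sigma(x+z)$. By \eqref{reproducing}, Fubini's theorem and polar coordinates in $z=y-x$,
\[
\frac d{d\rho}\io\sigma:D(\eta_\rho*\vp)\,dy=-\frac1\rho\int_0^\rho\eta_\rho'(s)\,s\,\cH^{n-1}(\partial B_s)\int\omega(x):\tau_s[\sigma](x)\,dx\,ds.
\]
For $s<\rho\le\delta$ we have $\supp\omega\subset\Omega_s$. By Lemma \ref{lem:torque}, the inner integral is at most $C\rho^\gamma|\nabla\vp|_{a'}$ in absolute value. Furthermore,
\[
\int_0^\rho|\eta_\rho'(s)|\,s\,\cH^{n-1}(\partial B_s)\,ds=\int|z|\,|\nabla\eta(z)|\,dz
\]
is independent of $\rho$. The derivative above is thus bounded by $C\rho^{\gamma-1}|\nabla\vp|_{a'}$. Since $\eta_\rho*\vp\to\vp$ in $C^1$ as $\rho\to0$, integration over $(0,\delta)$ completes the proof.
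\end{proof}

\begin{Prop}\label{prop:key}
Let $(v_k,\sigma_k)$ be balanced pairs with $v_k\rh v$ in $V_p$. Suppose that $\sigma_k=G_k+H_k$, where $(G_k)$ is bounded in $L^{p'}(\Omega,\Sym)$, $(H_k)$ converges in $L^m(\Omega,\Sym)$, and
\[
e_k:=G_k:D(v_k-v)\ge0\qquad\text{a.e. in }\Omega.
\]
Then $e_k\to0$ in measure.
\end{Prop}

\begin{proof}
Since $m\le2<p'$, the sequence $(\sigma_k)$ is bounded in $L^m$. Fix a ball $B$ with $\overline B\subset\Omega$. We claim that
\begin{equation}\label{null}
\int_BG_k:D\vp_k\,dx\to0\qquad\text{if }\vp_k\rh0\text{ in }W_0^{1,a'}(B,\R^n)\text{ and }\dv\vp_k=0.
\end{equation}
Indeed, for fixed $\delta$ we have $\eta_\delta*\vp_k\to0$ in $C^1$. So Lemma \ref{lem:mollify} gives
\[
\limsup_{k\to\infty}\Big|\int\sigma_k:D\vp_k\,dx\Big|\le C\delta^\gamma
\]
for all small $\delta$, and this upper limit is zero. Also $\int H_k:D\vp_k\,dx\to0$, because $(H_k)$ converges in $L^a$. This proves \eqref{null}.

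Let $\zeta\in C_0^\infty(B,[0,1])$, $w_k:=v_k-v$ and $y_k:=\zeta w_k$. Then $y_k\rh0$ in $W_0^{1,p}(B,\R^n)$ and $w_k\to0$ in $L^p$. Given $\eps>0$, take $z_k$ and $E_k$ from Lemma \ref{lem:trunc}. The constants $C$ below do not depend on $\eps$ or $k$.

We have $\nabla z_k=\nabla y_k$ a.e.\ in $B\setminus E_k$, so $\dv z_k=\nabla\zeta\cdot w_k$ there. Hence $\limsup_k|\dv z_k|_p\le C\eps$. The fields $\psi_k:=\mathcal B(\dv z_k)$ therefore satisfy
\[
\limsup_{k\to\infty}|\nabla\psi_k|_p\le C\eps.
\]
Since $(z_k)$ is bounded in $W^{1,\infty}$ and tends to zero uniformly, $z_k\rh0$ and $\psi_k\rh0$ in $W_0^{1,a'}(B,\R^n)$. Thus \eqref{null} applies to $\vp_k:=z_k-\psi_k$. Now
\[
\begin{aligned}
\int_BG_k:D\vp_k\,dx={}&\int_{B\setminus E_k}\zeta e_k\,dx+\int_{B\setminus E_k}G_k:(w_k\otimes\nabla\zeta)\,dx\\
&+\int_{E_k}G_k:Dz_k\,dx-\int_BG_k:D\psi_k\,dx.
\end{aligned}
\]
By H\"older's inequality, the second term on the right tends to zero, and the last two are at most $C\eps+o(1)$ in absolute value. Consequently,
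\[
\limsup_{k\to\infty}\int_{B\setminus E_k}\zeta e_k\,dx\le C\eps.
\]
The sequence $(e_k)$ is bounded in $L^1$, and $\limsup_k|E_k|\le\eps^p$. Applying the Cauchy--Schwarz inequality on $B\setminus E_k$ and on $E_k$, we obtain
\[
\limsup_{k\to\infty}\int_B(\zeta e_k)^{1/2}\,dx\le C\big(\eps^{1/2}+\eps^{p/2}\big).
\]
As $\eps$, $\zeta$ and $B$ are arbitrary and $|\Omega|<\infty$, it follows that $e_k\to0$ in measure.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:example}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
We may assume $m\le2$. The pairs $(u_k,S(Du_k)-F_k)$ are balanced. Put
\[
G_k:=S(Du_k)-S(Du),\qquad H_k:=S(Du)-F_k.
\]
By \eqref{growth} and \eqref{monotone}, Proposition \ref{prop:key} applies. Along a subsequence we thus have
\begin{equation}\label{ek}
\big(S(Du_k)-S(Du)\big):(Du_k-Du)\to0\qquad\text{a.e. in }\Omega.
\end{equation}
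Fix a point $x$ at which \eqref{ek} holds and $S(x,\cdot)$ is continuous and strictly monotone. Let $A:=Du(x)$. For $\lambda>0$,
\[
c(\lambda):=\min_{Z\in\Sym,\ |Z|=1}\big(S(x,A+\lambda Z)-S(x,A)\big):Z>0.
\]
The function $t\mapsto S(x,A+tZ):Z$ is increasing. So if $|Du_k(x)-A|\ge\lambda$, the expression in \eqref{ek} is at least $\lambda c(\lambda)$ at $x$. This can happen only for finitely many $k$. Hence
\begin{equation}\label{aeconv}
Du_k\to Du\qquad\text{a.e. in }\Omega.
\end{equation}
Since $(S(Du_k))$ is bounded in $L^{p'}$, \eqref{aeconv} implies $S(Du_k)\rh S(Du)$ in $L^{p'}$. By Lemma \ref{lem:closed}, the pair $(u,S(Du)-F)$ is balanced, so $u$ is a flux solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $f=-\dv F$ with $F\in L^2(\Omega,\Sym)$. For $k\ge1$ define $\mathcal A_k:V_3\to V_3^*$ by
\[
\langle\mathcal A_kv,\vp\rangle:=\io\Big(S(Dv)+\frac1k|Dv|Dv-v\otimes v\Big):D\vp\,dx+\alpha\io v\cdot\vp\,dx.
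\]
The convective part maps weakly convergent sequences to strongly convergent ones, because $V_3$ embeds compactly in $L^3$. The remaining part is bounded, continuous and monotone. Hence $\mathcal A_k$ is pseudomonotone. By the density of $\cV$, we have $\int v\otimes v:Dv\,dx=0$ for all $v\in V_3$. So $\mathcal A_k$ is coercive by \eqref{growth} and Korn's inequality.

A bounded, coercive, pseudomonotone operator on a separable reflexive space is surjective \cite[Chapter 2, Theorem 2.7]{Lions}. Since $V_3\subset X$, there is $u_k\in V_3$ with $\mathcal A_ku_k=f$. Testing with $u_k$ gives
\begin{equation}\label{energyk}
\io S(Du_k):Du_k\,dx+\frac1k|Du_k|_3^3+\alpha|u_k|_2^2=\langle f,u_k\rangle.
\end{equation}
By \eqref{growth} and the inequalities of Korn and Young, $(u_k)$ is bounded in $X$ and $|Du_k|_3^3\le Ck$. Passing to a subsequence, $u_k\rh u$ in $X$, with $u\in V_p$. Let
\[
F_k:=F-\frac1k|Du_k|Du_k.
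\]
Then $|F_k-F|_{3/2}^{3/2}=k^{-3/2}|Du_k|_3^3\le Ck^{-1/2}\to0$.

Each $u_k$ lies in $L^3$ and is a weak solution of \eqref{system} with force $-\dv F_k$. By Proposition \ref{prop:equiv} it is a flux solution. Theorem \ref{thm:compact} with $m=3/2$ shows that $u$ is a flux solution with force $f$, and that \eqref{aeconv} holds along a subsequence.

Since $S(Du_k):Du_k\ge-c_1$, Fatou's lemma and \eqref{energyk} give \eqref{energy}. Finally, if $\alpha>0$ or $p\ge2n/(n+2)$, then $X\subset L^2$. In these cases $u$ is a weak solution by Proposition \ref{prop:equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Gavrilov \cite{Gav} constructed a nonzero smooth steady solution $W$ of the incompressible Euler equations in $\R^3$ with compact support. After a dilation, $\supp W\subset B_1$. Thus $\dv W=0$, and $\int W\otimes W:D\vp\,dx=0$ for all solenoidal $\vp\in C_0^\infty(\R^3,\R^3)$.

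Choose disjoint balls $B(x_j,r_j)$ in a compact subset of $\Omega$, with $r_j=c\,2^{-j}$. Put
\[
W_j(x):=r_j^{-3/2}\,W\Big(\frac{x-x_j}{r_j}\Big),\qquad u_k:=\sum_{j=1}^kW_j,\qquad F_k:=S(Du_k).
\]
The supports of the $W_j$ are disjoint, so $u_k$ is again a steady Euler flow. Hence it satisfies \eqref{weak} with $\alpha=0$ and $F=F_k$. We have
\[
|W_j|_2=|W|_2,\qquad|\nabla W_j|_p^p=r_j^{3-5p/2}|\nabla W|_p^p.
\]
Since $p<6/5$, the sequence $(u_k)$ converges in $V_p$ to $u=\sum_jW_j$, and $u\notin L^2_{loc}$. By \eqref{growth}, $F_k\to F:=S(Du)$ in $L^{p'}$. Proposition \ref{prop:equiv} and Theorem \ref{thm:compact} show that $u$ is a flux solution. Equality in \eqref{energy} holds by the definition of $F$.
\end{proof}

\appendix

\section{Fluids with a yield stress}\label{app}

Proposition \ref{prop:key} also covers the Herschel--Bulkley law, in which a multivalued plastic term is added to $S$. In the range \eqref{known}, existence for laws of this kind was proved in \cite{BGMS}.

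\begin{Prop}
Under the assumptions of Theorem \ref{thm:main}, let $g>0$. There are $u\in V_p\cap X$ and $\Lambda\in L^\infty(\Omega,\Sym)$ with
\[
|\Lambda|\le g\quad\text{a.e.},\qquad\Lambda=g\,\frac{Du}{|Du|}\quad\text{a.e. in }\{Du\ne0\},
\]
such that \eqref{flux} holds with $S(Du)+\Lambda$ in place of $S(Du)$. If $\alpha>0$ or $p\ge2n/(n+2)$, then \eqref{weak} holds with the same replacement.
\end{Prop}

\begin{proof}
Let $\Lambda_k(A):=g(k^{-2}+|A|^2)^{-1/2}A$. This map is the gradient of a convex function, $|\Lambda_k|\le g$ and $\Lambda_k(A):A\ge0$. Add $\Lambda_k(Dv)$ to the stress in the definition of $\mathcal A_k$. As in the proof of Theorem \ref{thm:main}, we obtain solutions $u_k\rh u$ in $X$ and tensors $F_k\to F$ in $L^{3/2}$. By Lemma \ref{lem:equiv}, the pairs $(u_k,G_k+H_k)$ are balanced, where
\[
G_k:=S(Du_k)-S(Du)+\Lambda_k(Du_k)-\Lambda_k(Du),\qquad H_k:=S(Du)+\Lambda_k(Du)-F_k.
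\]
The sequence $(G_k)$ is bounded in $L^{p'}$, and $(H_k)$ converges in $L^{3/2}$ by dominated convergence. Moreover, $G_k:D(u_k-u)$ is not smaller than the nonnegative expression in \eqref{ek}. So Proposition \ref{prop:key} gives \eqref{ek}, and hence \eqref{aeconv}, along a subsequence.

Passing to a further subsequence, $\Lambda_k(Du_k)$ converges weakly$^*$ in $L^\infty$ to some $\Lambda$ with $|\Lambda|\le g$. By \eqref{aeconv}, it converges a.e.\ to $gDu/|Du|$ on $\{Du\ne0\}$, which identifies $\Lambda$ there. Lemma \ref{lem:closed} shows that $(u,S(Du)+\Lambda-F)$ is balanced. The last assertion follows from Lemma \ref{lem:equiv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A. Abbatiello, E. Feireisl, \emph{On a class of generalized solutions to equations describing incompressible viscous fluids}, Ann. Mat. Pura Appl. 199 (2020), 1183--1195.

\bibitem{AcF} E. Acerbi, N. Fusco, \emph{An approximation lemma for $W^{1,p}$ functions}, in: Material Instabilities in Continuum Mechanics, Oxford Univ. Press, 1988, 1--5.

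\bibitem{AO} S.S. Antman, J.E. Osborn, \emph{The principle of virtual work and integral laws of motion}, Arch. Rational Mech. Anal. 69 (1979), 231--262.

\bibitem{AMS} I. Arkoudis, J. Mederski, A. Szulkin, \emph{On a critical curl-curl system of Lane--Emden type}, arXiv:2610.21747.

\bibitem{BM} L. Boccardo, F. Murat, \emph{Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations}, Nonlinear Anal. 19 (1992), 581--597.

\bibitem{BDF} D. Breit, L. Diening, M. Fuchs, \emph{Solenoidal Lipschitz truncation and applications in fluid mechanics}, J. Differential Equations 253 (2012), 1910--1942.

\bibitem{BGMS} M. Bul\'{\i}\v{c}ek, P. Gwiazda, J. M\'alek, A. \'Swierczewska-Gwiazda, \emph{On steady flows of incompressible fluids with implicit power-law-like rheology}, Adv. Calc. Var. 2 (2009), 109--136.

\bibitem{BMS} J. Burczak, S. Modena, L. Sz\'ekelyhidi, \emph{Non uniqueness of power-law flows}, Comm. Math. Phys. 388 (2021), 199--243.

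\bibitem{DMS} L. Diening, J. M\'alek, M. Steinhauer, \emph{On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications}, ESAIM Control Optim. Calc. Var. 14 (2008), 211--232.

\bibitem{DRW} L. Diening, M. R\r{u}\v{z}i\v{c}ka, J. Wolf, \emph{Existence of weak solutions for unsteady motions of generalized Newtonian fluids}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 1--46.

\bibitem{DM} R.J. DiPerna, A. Majda, \emph{Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow}, J. Amer. Math. Soc. 1 (1988), 59--95.

\bibitem{FMS1} J. Frehse, J. M\'alek, M. Steinhauer, \emph{An existence result for fluids with shear dependent viscosity---steady flows}, Nonlinear Anal. 30 (1997), 3041--3049.

\bibitem{FMS2} J. Frehse, J. M\'alek, M. Steinhauer, \emph{On analysis of steady flows of fluids with shear-dependent viscosity based on the Lipschitz truncation method}, SIAM J. Math. Anal. 34 (2003), 1064--1083.

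\bibitem{Galdi} G.P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{Gav} A.V. Gavrilov, \emph{A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.

\bibitem{Lad} O.A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, 2nd ed., Gordon and Breach, 1969.

\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{RT} P.-A. Raviart, J.-M. Thomas, \emph{A mixed finite element method for 2nd order elliptic problems}, Lecture Notes in Math. 606, Springer, 1977, 292--315.

\bibitem{Ruz} M. R\r{u}\v{z}i\v{c}ka, \emph{A note on steady flow of fluids with shear dependent viscosity}, Nonlinear Anal. 30 (1997), 3029--3039.

\end{thebibliography}

\end{document}
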